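\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\odd}{\operatorname{odd}}

\title{Triangle decompositions of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a $C>0$ such that for $(\log n)^Cn^{-1/2}\le p\le n^{-1/4}$, with high probability all but $(\frac14+o(1))n$ edges of $G(n,p)$ can be covered by edge-disjoint triangles. If $G(n,p)$ is conditioned on the necessary divisibility conditions, then all of its edges can be covered. The constant $\frac14$ and the exponent $-\frac12$ are both best possible. Together with a theorem of Delcourt, Kelly and Postle, which needs $p\ge n^{-1/3+o(1)}$, this proves a conjecture of Yuster from 2007 up to a polylogarithmic factor in $p$. The proof converts this non-monotone problem into a robustness problem about random sparsifications.
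\end{abstract}

\section{Introduction}

Deciding when the edges of a graph can be split into triangles is one of the oldest questions in combinatorics. A \emph{triangle packing} of $G$ is a set of edge-disjoint triangles in $G$, its \emph{leave} is the graph of uncovered edges, and it is a \emph{triangle decomposition} if the leave is empty. A graph with a triangle decomposition is \emph{divisible}: its degrees are even and its number of edges is a multiple of $3$. Kirkman~\cite{Kirkman} showed that divisibility suffices for complete graphs, and Keevash~\cite{Keevash} showed that it suffices for dense quasirandom graphs.

For the binomial random graph $G(n,p)$ there are two evident obstacles. Firstly, deleting triangles preserves the parities of degrees. So every leave of $G$ has at least $\odd(G)/2$ edges, where $\odd(G)$ is the number of vertices of odd degree. Secondly, an edge can only be covered if it lies in a triangle, and for $p=o(n^{-1/2})$ almost no edge does. In 2007, Yuster~\cite{Yuster} conjectured that once $p$ exceeds a suitable constant multiple of $\sqrt{\log n/n}$, there is a triangle packing with a leave of at most $3n$ edges with high probability (\emph{whp}), that is, with probability tending to $1$. The strongest result towards this that we know of is the following.

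\begin{thm}[Delcourt, Kelly, Postle~\cite{DKP}]\label{thm:DKP}
Let $\beta>0$ and $p\ge n^{-1/3+\beta}$. Then whp $G(n,p)$ has a triangle packing whose leave has at most $n+O(1)$ edges.
\end{thm}

Here we reach the conjectured exponent. We also find the asymptotically smallest leave, and obtain exact decompositions when divisibility allows them.

\begin{thm}[main result]\label{thm:main}
There is $C>0$ such that the following hold for $(\log n)^Cn^{-1/2}\le p\le n^{-1/4}$.
\begin{enumerate}[(i)]
\item Whp $G=G(n,p)$ has a triangle packing whose leave has at most $\odd(G)/2+\sqrt n$ edges. In particular, whp its smallest leave has $(\frac14+o(1))n$ edges.
\item If $G$ is distributed as $G(n,p)$ conditioned on being divisible, then whp $G$ has a triangle decomposition.
\end{enumerate}
\end{thm}

The ranges of $p$ in these two theorems overlap, so we obtain the following.

\begin{cor}\label{cor:Yuster}
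For all $p\ge(\log n)^Cn^{-1/2}$, whp $G(n,p)$ has a triangle packing whose leave has at most $n+O(1)$ edges.
\end{cor}

Thus the exponent of the threshold in Yuster's problem is $-\frac12$. We do not obtain the conjectured power of $\log n$, and our constant $C$ is large.

\paragraph{Related work: robustness.}
A related result is the robust Corr\'adi--Hajnal theorem of Allen, B\"ottcher, Corsten, Davies, Jenssen, Morris, Roberts and Skokan~\cite{ABC}. They show that triangle factors in a dense host survive random sparsification down to the threshold of Johansson, Kahn and Vu~\cite{JKV}. Their proof rests on two principles: the available structures are evenly distributed on a local scale, and the relevant counts are determined before the random edges being tested are revealed.

Having a triangle decomposition is not a monotone property, so it is not obviously a robustness question. We show that a two-stage revealing argument makes it one, and then prove a suitable local distribution lemma. To pass from local distribution to sparsification, \cite{ABC} uses entropy. We use the theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP} for this step, as Pham, Sah, Sawhney and Simkin~\cite{PSSS} did in their alternative proof of the result of~\cite{ABC}.

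\paragraph{Related work: decompositions.}
For fractional triangle decompositions of $G(n,p)$, Mahabaduge and Simkin~\cite{MS} reached $p=n^{-4/11+o(1)}$, and Joos and Smith~\cite{JS} reached $p=n^{-1/2+o(1)}$. Combining absorbers with~\cite{FKNP} is an idea of Sah, Sawhney and Simkin~\cite{SSS}, who studied Steiner triple systems in random hypergraphs. Like~\cite{DKP}, we start from the omni-absorbers of Delcourt and Postle~\cite{DP} and replace their edges by gadgets. Triangulated cycles appear as absorbing gadgets in the work of Kwan, Sah, Sawhney and Simkin~\cite{KSSS}. Our comparison of the triangles of $G(n,p)$ with independent triples is in the spirit of Riordan~\cite{Riordan} and Heckel~\cite{Heckel}, and uses an interpolation argument going back to McDiarmid~\cite{McD}.

\paragraph{Organisation.}
Section~\ref{sec:prelim} contains notation and tools. In Section~\ref{sec:overview} we state our main technical theorem and outline its proof. Section~\ref{sec:frames} introduces our gadgets and states the Local Distribution Lemma. This lemma is applied in Section~\ref{sec:build} and proved in Section~\ref{sec:LDL}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:reduction} and close with some problems in Section~\ref{sec:conclude}.

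\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\paragraph{Basics:}
Throughout, $n$ is sufficiently large and $\La:=\log n$. The constants implicit in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\paragraph{Graphs:}
Unless stated otherwise, graphs have vertex set $[n]$ and are identified with their edge sets. We write $\Delta(G)$ for the maximum degree. We write $\Delta_2(G)$ and $\delta_2(G)$ for the largest and smallest \emph{codegree} $|N_G(u)\cap N_G(v)|$ over distinct $u,v$. A graph is \emph{decomposable} if it has a triangle decomposition.

\paragraph{Triples:}
For a set $F$ of triples in $[n]$, let $\partial F$ be the graph of pairs that they cover. We call $F$ a \emph{packing} if no pair is covered twice, and say that $F$ \emph{avoids} a graph $\Gamma$ if $\partial F\cap\Gamma=\emptyset$. A \emph{$q$-random} subset contains each element independently with probability $q$. A random set $F$ is \emph{$q$-spread} if $\PP[F_0\subseteq F]\le q^{|F_0|}$ for every $F_0$.

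\subsection{Probabilistic tools}

A family of indicator variables is \emph{read-$k$} if they are functions of a collection of independent variables, each of which influences at most $k$ of them. The following is a consequence of the bound of Gavinsky, Lovett, Saks and Srinivasan~\cite{GLSS}. For $k=1$ it is Chernoff's inequality.

\begin{lemma}\label{lem:readk}
If $\Sigma$ is the sum of a read-$k$ family and has mean $\mu$, then for $u>0$,
\[\PP[|\Sigma-\mu|\ge u]\le2\exp\Big(-\frac{u^2}{2k(\mu+u)}\Big).\]
\end{lemma}

\begin{thm}[Frankston, Kahn, Narayanan, Park~\cite{FKNP}]\label{thm:FKNP}
There is $K_0$ with the following property. Let $F$ be a $q$-spread random subset of a finite set $U$ with $|U|\ge2$. Then a $\min\{1,K_0q\log|U|\}$-random subset of $U$ contains a possible value of $F$ with probability at least $\frac12$.
\end{thm}

\subsection{Matchings, transversals and omni-absorbers}

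We use the following special case of~\cite[Theorem 1.2]{EGJ}.

\begin{thm}[Ehard, Glock, Joos~\cite{EGJ}]\label{thm:EGJ}
There is $c>0$ such that the following holds for all large $D$. Let $H$ be a $3$-uniform hypergraph with maximum degree at most $D$ and at most $\exp(D^{c^2})$ edges, any two of which share at most one vertex. Suppose we are given at most $\exp(D^{c^2})$ sets $E\subseteq E(H)$, each of size at least $D^{3/2}$. Then $H$ has a matching containing $(1\pm D^{-c})|E|/D$ edges of each given set $E$.
\end{thm}

\begin{thm}[Haxell~\cite{Haxell}]\label{thm:Haxell}
If the vertices of a graph of maximum degree at most $k$, where $k\ge1$, are partitioned into classes of size at least $2k$, then some independent set meets every class.
\end{thm}

Next is the refined omni-absorber theorem, in the case of triangles.

\begin{thm}[Delcourt, Postle~\cite{DP}]\label{thm:DP}
There is $C_0\ge1$ such that for every graph $X$ with $\Delta(X)\le n/C_0$ there are a graph $A$, edge-disjoint from $X$, and a family $\cH$ of triangles of $X\cup A$ with the following properties.
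\begin{enumerate}[(i)]
\item $\Delta(A)\le C_0\max\{\Delta(X),\sqrt n\log n\}$.
\item Every edge lies in at most $C_0$ members of $\cH$, and every member of $\cH$ has at most one edge in $X$.
\item For every divisible $X'\subseteq X$, some $\cQ(X')\subseteq\cH$ is a triangle decomposition of $X'\cup A$.
\end{enumerate}
\end{thm}

\subsection{Conditioning on divisibility}

\begin{lemma}\label{lem:parity}
Let $n^{-1/2}\le p\le\frac12$ and $G=G(n,p)$. Then whp $\odd(G)=(\frac12+o(1))n$. Moreover, if an event $\cE$ depends only on the pairs meeting two given vertices and on randomness independent of $G$, then $\PP[\cE\mid G\text{ is divisible}]\le5\,\PP[\cE]$.
\end{lemma}

\begin{proof}
Let $m\in\{n-2,n\}$. The degree parities of $G(m,p)$, together with its number of edges modulo $3$, form a random element of an abelian group of order $3\cdot2^{m-1}$. The characters are indexed by a cut of the vertex set and a residue $j$ modulo $3$. Each is a product over the edges present of sixth roots of unity $\zeta$. Here $\zeta\ne1$ for all pairs if $j\ne0$, and for the pairs in the cut if $j=0$. When $\zeta\ne1$ we have $|1-p+p\zeta|\le e^{-p/4}$. So the expectations of the non-trivial characters have total modulus at most
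\[\sum_{1\le u\le m/2}m^ue^{-pum/8}+2^me^{-pm(m-1)/8}=o(1).\]
Hence every group element has probability $(1+o(1))/(3\cdot2^{m-1})$. The case $m=n$ gives the first statement and the probability that $G$ is divisible. The case $m=n-2$ shows that conditioning on the pairs at two vertices multiplies this probability by at most $4+o(1)$. Bayes' rule now gives the second statement.
\end{proof}

\section{The main technical result and its proof overview}\label{sec:overview}

Let $\sqrt n\La^4\le d\le n^{3/4}$. We call a triple of graphs $(\Gamma,X,L)$ \emph{$d$-admissible} if $X$ and $L$ are edge-disjoint subgraphs of $\Gamma$, the graph $X\cup L$ is divisible, and
\[\Delta(\Gamma)\le n^{4/5},\qquad\Delta(X)\le2d,\qquad\delta_2(X)\ge\frac{d^2}{2n},\qquad\Delta(L)\le\frac d{\La^4}.\]
An \emph{absorber} for $(\Gamma,X,L)$ is a packing $F$ avoiding $\Gamma$ such that $X\cup L\cup\partial F$ is decomposable. We reduce Theorem~\ref{thm:main} to the statement that absorbers survive random sparsification.

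\begin{thm}[main technical theorem]\label{thm:tech}
If $(\Gamma,X,L)$ is $d$-admissible and $q\ge d\La^{134}/n^2$, then a $q$-random set of triples contains an absorber with probability at least $1-2^{-\La}$.
\end{thm}

The reduction goes as follows. We select a random packing $W$ in $G$ and reveal $\Gamma=G\setminus\partial W$. Most of $\Gamma$ can be covered by triangles, leaving a reserve $X$ and a very sparse graph $L$. Given $\Gamma$, the packing $W$ still behaves like a random set of triples. It therefore contains an absorber $F$, and the triangles of $W\setminus F$ cover their own edges. Unused triangles do no harm, which makes the problem monotone.

Theorem~\ref{thm:tech} is a consequence of the following proposition.

\begin{prop}[spread absorbers]\label{prop:spread}
Every $d$-admissible triple has a random absorber which is $(d\La^{131}/n^2)$-spread.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
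By Proposition~\ref{prop:spread} and Theorem~\ref{thm:FKNP}, a $(3K_0d\La^{132}/n^2)$-random set of triples contains an absorber with probability at least $\frac12$. A $q$-random set contains the union of $\lceil\La\rceil$ independent such sets.
\end{proof}

Let us outline the proof of Proposition~\ref{prop:spread}. We think of the triples of $F$ as \emph{black}, and of the triangles decomposing $X\cup L\cup\partial F$ as \emph{white}. We need about $\frac32\log n$ of entropy for each black triangle. This is what a polygon with random vertices provides when it is triangulated in alternating colours. So we take an omni-absorber $A$ for $X$ and replace each of its edges by a long path with random inner vertices. Each triangle of $\cH$ then becomes a polygon, which we triangulate. The Local Distribution Lemma (Lemma~\ref{lem:LDL}) shows that the resulting black triangles are spread, whichever members of $\cH$ are eventually used.

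The price is that the edges of the paths have to be covered as well, and there are too many of them to be covered with the help of $X$. However, they form a graph with small codegrees, and a random greedy process removes almost all of this graph in hexagons. Each hexagon costs one well-spread black triangle. What remains is sparse enough to be exchanged for edges of $X$, using a second family of polygons. The unused part of $X$ then tells us which members of $\cH$ to take.

\section{Frames and their labellings}\label{sec:frames}

Set $h:=\lceil\La\rceil$ and $r:=3h+2$. A \emph{link} is a path with $r$ edges whose ends are distinct vertices of $[n]$ and whose inner vertices are new objects, called \emph{free positions}. Different links have disjoint sets of free positions, but may have the same ends. A \emph{frame} consists of three distinct vertices of $[n]$, its \emph{roots}, where each two roots are joined either by a link or by a single edge, called a \emph{real side}. At least one link must be used. A frame is thus a cycle, which we regard as a polygon.

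We call a set of triangles in a frame \emph{connected} if it is connected under the relation of sharing a free position.

\begin{lemma}\label{lem:disc}
Every frame can be triangulated by chords, and the triangles coloured black and white, so that the following hold.
\begin{enumerate}[label={\upshape(D\arabic*)}]
\item\label{D1} Each chord lies in one black and one white triangle. Each edge of a link lies in a black triangle, and each real side lies in a white triangle.
\item\label{D2} Each free position lies in at most three black triangles, and no black triangle contains two roots.
\item\label{D3} Suppose that a connected set $S$ of fewer than $h$ black triangles contains more than one root. Then it contains exactly two, they form a real side, and some member of $S$ shares a chord with the white triangle on that side.
\end{enumerate}
\end{lemma}

\begin{proof}
Given paths $\alpha_0\alpha_1\dots\alpha_j$ and $\beta_0\gamma_1\beta_1\dots\gamma_j\beta_j$, the \emph{arm of length $j$} on them consists of the white triangles $\alpha_{i-1}\beta_{i-1}\beta_i$ and the black triangles $\beta_{i-1}\gamma_i\beta_i$ and $\alpha_{i-1}\beta_i\alpha_i$, for $i\in[j]$. It triangulates the region between the paths. The pair $\alpha_0\beta_0$ lies in a white triangle. The edges of the paths, and the \emph{head} $\alpha_j\beta_j$, lie in black triangles.

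If two links meet at a root $z$, an \emph{arm at $z$} consists of the black triangle $z\alpha_0\beta_0$, where $\alpha_0$ and $\beta_0$ are the neighbours of $z$, followed by an arm running along the links away from $z$. If its length is $j$, it uses $j+1$ edges of its first link and $2j+1$ edges of its second.

\emph{No real side.} Let the roots be $z_1,z_2,z_3$, with indices modulo $3$. Take an arm of length $h$ at each $z_i$, with its first link leading to $z_{i+1}$. As $(h+1)+(2h+1)=r$, the three heads form a triangle, which we colour white.

\emph{One real side $ab$.} Let $c$ be the third root. Take an arm of length $h-1$ with $\alpha_0=a$ and $\beta_0=b$, and an arm of length $h+1$ at $c$ with its first link leading to $b$. These use $(h-1)+(2h+3)=r$ edges of the link $ac$, and $(2h-2)+(h+2)=r-2$ edges of the link $bc$. The two remaining edges are consecutive, and we put a black triangle on them. Its third side forms a white triangle with the two heads.

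\emph{Two real sides $va$ and $vb$.} Let the link be $a=t_0,\dots,t_r=b$. For $0\le i\le h$ take the black triangle $t_{3i}t_{3i+1}t_{3i+2}$ and the white triangle $vt_{3i}t_{3i+2}$. For $0\le i<h$ take the black triangle $vt_{3i+2}t_{3i+3}$.

Properties \ref{D1} and \ref{D2} can be read off. A connected set joining the two ends of an arm contains a black triangle for each index $i$, and the same holds for a connected set containing $a$ and $b$ in the last case. So in \ref{D3} the roots in $S$ are the ends of a real side. In the last two cases, each of $a$ and $b$ lies in just one black triangle, and this shares a chord with the white triangle on the real side at that root. This proves \ref{D3}.
\end{proof}

We fix such a triangulation for each frame. Let $\sqrt n\le\Delta'\le\Delta\le n^{4/5}$. A \emph{$(\Delta,\Delta')$-system} is a family of frames such that each vertex is a root of at most $\Delta$ frames and an end of at most $\Delta'$ links, and each link and each real side belongs to at most $C_0$ frames. Here $C_0$ is the constant of Theorem~\ref{thm:DP}. A \emph{selection} is a subfamily in which no two frames share a link.

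Let $\cA$ be the graph, on $[n]$ and the free positions, formed by the sides of all black triangles of the system. Let $\cA_0\subseteq\cA$ consist of the edges of the links. By \ref{D2}, every edge of $\cA$ contains a free position. A \emph{labelling} $\phi$ maps the free positions to $[n]$, and is extended by the identity on $[n]$. Given a graph $\Gamma$ containing all real sides, $\phi$ is \emph{$\Gamma$-proper} if it maps the edges of $\cA$ injectively to pairs of distinct vertices which are not edges of $\Gamma$. We then write
\[B:=\phi(\cA),\qquad Y:=\phi(\cA_0),\]
and let $F(\cS)$ be the set of images of the black triangles of a selection $\cS$. This is a packing avoiding $\Gamma$.

Suppose that $\cS$ uses every link, and that the real sides of its frames are distinct and form the graph $R(\cS)$. Then by \ref{D1} the images of the white triangles show that
\begin{equation}\label{eq:white}
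Y\subseteq\partial F(\cS)\quad\text{and}\quad\big(\partial F(\cS)\setminus Y\big)\cup R(\cS)\text{ is decomposable.}
\end{equation}

\begin{lemma}[Local Distribution Lemma]\label{lem:LDL}
Consider a $(\Delta,\Delta')$-system, a graph $\Gamma$ containing its real sides with $\Delta(\Gamma)\le n^{9/10}$, and a graph $X$ with $\Delta(X)\le2d$, where $d\ge\sqrt n$. There is a random $\Gamma$-proper labelling which always satisfies
\begin{enumerate}[label={\upshape(L\arabic*)}]
\item\label{L1} $\Delta(B)\le\Delta\La^2$ and $\Delta(Y)\le\Delta'\La^2$,
\item\label{L2} $|N_Y(u)\cap N_X(v)|\le2d\Delta'\La^2/n$ for all $u,v\in[n]$,
\item\label{L3} $\Delta_2(\partial F(\cS))\le\Delta^2\La^4/n$ for every selection $\cS$,
\end{enumerate}
and is such that for every set $F_0$ of triples,
\begin{equation}\label{eq:LDL}
\PP\big[F_0\subseteq F(\cS)\text{ for some selection }\cS\big]\le\big(\Delta\La^3/n^2\big)^{|F_0|}.
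\end{equation}
\end{lemma}

In \eqref{eq:LDL} the selection may depend on the labelling in any way. This is what allows us to choose it last.

\section{Building absorbers}\label{sec:build}

In this section we deduce Proposition~\ref{prop:spread} from Lemma~\ref{lem:LDL}.

\subsection{Removing hexagons}

\begin{lemma}\label{lem:hex}
Let $\sqrt n\le\Delta\le n^{4/5}$, and let $Y\subseteq\Gamma$ be graphs with $\Delta(\Gamma)\le n^{9/10}$, $\Delta(Y)\le\Delta$ and $\Delta_2(Y)\le\Delta^2/n$. There are a $(\Delta\La^{127}/n^2)$-spread random packing $F$ avoiding $\Gamma$ and a random subgraph $Y'\subseteq Y$ such that
\begin{enumerate}[(i)]
\item $(Y\setminus Y')\cup\partial F$ is decomposable and $\Delta(\partial F)\le\Delta$, and
\item $Y'$ has an orientation with all out-degrees at most $\Delta/\La^7$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K:=\Delta^2/n$ and $m:=\Delta/\La^7$, and start with $Y'=Y$ and $F=\emptyset$. Call a closed walk $axbycz$ in $Y'$ \emph{usable} if its six vertices are distinct and none of $ab,bc,ca$ lies in $\Gamma\cup\partial F$. As long as $Y'$ has a subgraph of minimum degree greater than $m$, choose a usable walk uniformly at random, delete its edges from $Y'$, and add $abc$ to $F$.

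The triangles $axb$, $byc$ and $cza$ cover the deleted edges and the sides of $abc$. Each of $a,b,c$ loses two edges of $Y'$ and gains two edges of $\partial F$. So (i) holds throughout. When the process stops, $Y'$ is $m$-degenerate, which gives (ii).

Suppose that $Y'$ has a subgraph of minimum degree greater than $m$ on a set $U$. Counting paths of length two gives $|U|m^2/4\le|U|^2K/2$, so $|U|\ge n/(2\La^{14})$. Hence $Y'$ has average degree at least $\Delta/(2\La^{21})$. Its largest eigenvalue is at least this, so it has at least $\Delta^6/(64\La^{126})$ closed walks of length six.

Between any two vertices, equal or not, $Y$ has at most $2K\Delta^2$ walks of length four. So among the closed walks of length six:
\begin{itemize}
\item at most $6n\Delta\cdot2K\Delta^2=12\Delta^5$ repeat a vertex at distance two;
\item at most $3n(\Delta K)^2=3\Delta^6/n$ repeat a vertex at distance three;
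\item at most $3n\cdot2n^{9/10}\cdot K\cdot2K\Delta^2=12n^{-1/10}\Delta^6$ have one of $ab,bc,ca$ in $\Gamma\cup\partial F$.
\end{itemize}
Therefore at least $\Delta^6/(128\La^{126})$ walks are usable. A given triple arises from at most $6K^3$ of them. So, whatever the history, it is chosen in a given step with probability at most $768\La^{126}/n^3$. There are at most $n\Delta$ steps. A union bound over the times at which the triples of a given set are chosen shows that $F$ is $(\Delta\La^{127}/n^2)$-spread.
\end{proof}

\subsection{Assembling the absorber}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $(\Gamma,X,L)$ be $d$-admissible. We proceed in four steps.

\emph{Step 1: preparing for every remainder in $X$.}
Let $A$, $\cH$ and $\cQ$ be given by Theorem~\ref{thm:DP} for $X$, so that $\Delta(A)\le2C_0d$. Introduce one link for each edge of $A$, with the same ends. Each member of $\cH$ becomes a frame, whose edge in $X$, if there is one, is a real side. This is a $(d\La,d\La)$-system. For every divisible $X'\subseteq X$, the family $\cQ(X')$ is a selection which uses every link and has $X'$ as its graph of real sides.

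Apply Lemma~\ref{lem:LDL} with $\Gamma$, obtaining graphs $B_1$ and $Y_1$, and write $F_1(X'):=F(\cQ(X'))$. By \eqref{eq:white},
\begin{equation}\label{eq:step1}
Y_1\subseteq\partial F_1(X')\subseteq B_1\quad\text{and}\quad\big(\partial F_1(X')\setminus Y_1\big)\cup X'\text{ is decomposable.}
\end{equation}
By \ref{L1}, and \ref{L3} applied to $\cQ(\emptyset)$, we have $\Delta(B_1)\le d\La^3$ and $\Delta_2(Y_1)\le(d\La^3)^2/n$. The graph $A$ is divisible, because $\cQ(\emptyset)$ decomposes it. As $Y_1$ has the same degree parities as $A$ and $r$ times as many edges, $Y_1$ is divisible too.

\emph{Step 2: thinning $Y_1$.}
Apply Lemma~\ref{lem:hex} to $Y_1\subseteq\Gamma\cup B_1$ with $\Delta=d\La^3$. We obtain a packing $F_2$ avoiding $\Gamma\cup B_1$ and a graph $Y'\subseteq Y_1$ such that
\begin{equation}\label{eq:step2}
(Y_1\setminus Y')\cup\partial F_2\text{ is decomposable.}
\end{equation}
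Moreover, $Y'\cup L$ has an orientation with all out-degrees at most $2d/\La^4$.

\emph{Step 3: covering $Y'\cup L$.}
At each vertex $v$, group the incoming edges into pairs, leaving at most one over. For each pair $av,bv$ create a frame with these two real sides and a new link from $a$ to $b$. If an edge $av$ is left over, pick $c\in\{v+1,v+2\}\setminus\{a\}$, with addition modulo $n$. Then create a frame with real side $av$ and new links from $c$ to $a$ and to $v$.

Each vertex is an end of at most $2d/\La^4+5$ links, so this is a $(2d\La^3,d/\La^3)$-system. The whole system is a selection. Apply Lemma~\ref{lem:LDL} with $X$, and with $\Gamma\cup B_1\cup\partial F_2$ in place of $\Gamma$. By \eqref{eq:white}, we obtain a packing $F_3$ avoiding $\Gamma\cup B_1\cup\partial F_2$ and a graph $Y_3\subseteq\partial F_3$ such that
\begin{equation}\label{eq:step3}
(\partial F_3\setminus Y_3)\cup Y'\cup L\text{ is decomposable.}
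\end{equation}

\emph{Step 4: covering $Y_3$ with the help of $X$.}
An \emph{option} for an edge $uw\in Y_3$ is a path $uxw$ in $X$. Every edge of $Y_3$ has at least $d^2/(2n)$ options. By \ref{L2}, an edge $ux\in X$ lies in at most
\[|N_{Y_3}(u)\cap N_X(x)|+|N_{Y_3}(x)\cap N_X(u)|\le\frac{4d^2}{n\La}\]
options. So each option shares an edge with at most $8d^2/(n\La)$ others, and Theorem~\ref{thm:Haxell} provides edge-disjoint options for all edges of $Y_3$. Let $X'$ be the unused part of $X$. Then
\begin{equation}\label{eq:step4}
Y_3\cup(X\setminus X')\text{ is decomposable.}
\end{equation}

The graphs in \eqref{eq:step2}--\eqref{eq:step4} are edge-disjoint, and their union is
\[Y_1\cup\partial F_2\cup\partial F_3\cup L\cup(X\setminus X').\]
This graph is therefore divisible. So are $Y_1$, $\partial F_2$, $\partial F_3$ and $X\cup L$, and hence so is $X'$. We may thus set $F:=F_1(X')\cup F_2\cup F_3$. This is a packing avoiding $\Gamma$. Adding the graph in \eqref{eq:step1} shows that $X\cup L\cup\partial F$ is decomposable, so $F$ is an absorber.

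If $F_0\subseteq F$, then $F_0$ splits into three parts. The first lies in $F(\cS)$ for some selection $\cS$ of Step~1, which is an event determined in that step. The other two lie in $F_2$ and $F_3$, and our bounds for these hold conditionally on all earlier steps. Summing over the splittings,
\[\PP[F_0\subseteq F]\le\Big(\frac{d\La^4+d\La^{130}+2d\La^6}{n^2}\Big)^{|F_0|}\le\Big(\frac{d\La^{131}}{n^2}\Big)^{|F_0|}.\qedhere\]
\end{proof}

\section{Proof of the Local Distribution Lemma}\label{sec:LDL}

We keep the notation of Lemma~\ref{lem:LDL}. Let $R$ be the graph of all real sides, so that $\Delta(R)\le2\Delta$, and put $K:=\Delta^2\La^4/n$. There are at most $2n\Delta'h$ free positions, each of degree $O(1)$ in $\cA$. Each frame has $O(h)$ triangles. So there are $O(n\Delta h)$ black triangles in total, and each vertex of $[n]$ lies in $O(\Delta h)$ of them.

\subsection{The random labelling}

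Regard the vertices of $[n]$ as already labelled, and label the free positions one at a time. At position $i$ choose the label uniformly at random, excluding a vertex $v$ in the following cases.
\begin{enumerate}[(a)]
\item The label $v$ has already been given to at least $20\Delta'h$ free positions.
\item We have $v=\phi(j)$ for a labelled $j$ which, in $\cA$, is adjacent to $i$ or has a common free neighbour with $i$.
\item For some labelled neighbour $j$ of $i$, the pair $v\phi(j)$ is in $\Gamma$ or is already the image of an edge of $\cA$.
\end{enumerate}
By (a), the images of $\cA$ and $\cA_0$ always have maximum degrees $O(\Delta h)$ and $O(\Delta'h)$, which gives \ref{L1}. The three rules exclude at most $n/10$, $O(1)$ and $O(n^{9/10})$ vertices respectively, so at least $n/2$ choices remain. By (b), the labelled neighbours of $i$ have distinct labels. Together with (b) and (c) at $i$, this shows that $\phi$ is $\Gamma$-proper.

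A \emph{pattern} is a map $\psi$ from a set $I$ of free positions to $[n]$. Its \emph{weight} is $(2/n)^{|I|}$, and it \emph{occurs} if $\phi$ extends it. As there are always $n/2$ choices, patterns with disjoint domains all occur with probability at most the product of their weights. In particular, in a family of patterns of total weight $\mu$,
\begin{equation}\label{eq:tail}
\PP[\text{some }t\text{ patterns with disjoint domains occur}]\le\mu^t/t!\le(e\mu/t)^t.
\end{equation}

\subsection{Codegrees}

\begin{claim}\label{cl:codeg}
With probability at least $\frac12$, properties \ref{L2} and \ref{L3} hold, and $|N_B(u)\cap N_R(v)|\le K$ for all $u,v\in[n]$.
\end{claim}

\begin{proof}
Fix a pair $ux$, and consider the patterns on the free positions of an edge of $\cA$ which send that edge to $ux$. Edges with two free positions contribute weight $O(n\Delta h)\cdot n^{-2}$, and edges at $u$ or $x$ contribute $O(\Delta h)\cdot n^{-1}$. The total weight is thus $O(\Delta h/n)$. For $\cA_0$ it is $O(\Delta'h/n)$.

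If \ref{L2} fails for $u,v$, then more than $2d\Delta'\La^2/n$ edges of $\cA_0$ are sent to pairs $ux$ with $x\in N_X(v)$. A constant proportion of these edges have disjoint sets of free positions. So \eqref{eq:tail} applies with $t=\Omega(d\Delta'\La^2/n)=\Omega(\La^2)$ and $\mu=O(t/\La)$, and the failure probability is $e^{-\Omega(\La^2)}$. The bound on $|N_B(u)\cap N_R(v)|$ follows in the same way.

For \ref{L3}, fix distinct $u,v$. A common neighbour $x$ in some $\partial F(\cS)$ arises from two edges of $\cA$ which are sent to $ux$ and $vx$. We bound the total weight of the corresponding patterns, over all $x$. Pairs of edges with no common free position contribute $n\cdot O(\Delta h/n)^2$. Otherwise the edges are $ij$ and $i'j$, where $j$ is free and is labelled $x$, and they belong to the same frame because $\cS$ is a selection. There are three cases.
\begin{itemize}
\item If $i$ and $i'$ are free, the contribution is $O(n\Delta h)\cdot n\cdot n^{-3}$.
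\item If exactly one of them is free, it is $O(\Delta h)\cdot n\cdot n^{-2}$.
\item If both are roots, then by \ref{D2} and \ref{D3} the pair $uv$ is a real side of the frame, and $j$ lies in a black triangle next to the white triangle on $uv$. This leaves $O(1)$ choices for $j$, and the contribution is $O(1)$.
\end{itemize}
The total weight is $O(K/\La^2)$.

Suppose that there are more than $K$ common neighbours, and choose a pair of edges for each. A free position labelled $u$ or $v$ is involved in $O(1)$ of these pairs, and any other free position in at most one. So $\Omega(K)$ patterns with disjoint domains occur. By \eqref{eq:tail} this has probability $e^{-\Omega(\La^4)}$. A union bound over $u$ and $v$ finishes the proof.
\end{proof}

Let $\cE$ be the event in Claim~\ref{cl:codeg}. The labelling required in Lemma~\ref{lem:LDL} is $\phi$ conditioned on $\cE$. It remains to prove \eqref{eq:LDL}.

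\subsection{Counting pieces}

Fix $F_0$ with $f:=|F_0|\ge1$ and put $H:=\partial F_0$. We may assume that $F_0\subseteq F(\cS)$ for some selection and some outcome in $\cE$. Then $F_0$ is a packing, $f\le n\Delta\La^2$, and
\begin{equation}\label{eq:H}
\Delta(H)\le\Delta\La^2,\qquad\Delta_2(H)\le K,\qquad|N_H(u)\cap N_R(v)|\le K\quad\text{for all }u,v.
\end{equation}

A \emph{piece} is a non-empty connected set $S$ of black triangles in a specified frame. Let $w(S)$ be the total weight of the patterns on the free positions of $S$ which map every triangle of $S$ to a member of $F_0$ and give different labels to the two ends of any chord between vertices of $S$. Put $y:=C_1\Delta\La^2/n^2$ for a large absolute constant $C_1$, and note that $y^2=C_1^2K/n^3$.

\begin{claim}\label{cl:pieces}
The sum of $w(S)$ over all pieces of size $s$ is at most $4f(17y)^s$ if $s<h$, and at most $4fn^2(17y)^s$ if $s\ge h$.
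\end{claim}

\begin{proof}
We assign a \emph{base} to each piece $S$. If $S$ contains no root, the base is any member of $S$. If $S$ contains exactly one root, or contains a root and has size at least $h$, the base is a member of $S$ containing a root. In the latter case we treat the other roots as free positions, which costs a factor of at most $n^2$. In all remaining cases, the base is the real side given by \ref{D3}.

The triangles of the frame form a tree under the relation of sharing a chord. We direct this tree away from the base. Each white triangle then has an \emph{entry side}, facing the base, and an opposite vertex, its \emph{apex}. It has at most two black children. Each child consists of one end of the entry side, the apex, and one further vertex.

We count patterns by first labelling the base, if it is a triangle. We then go through the white triangles in order of distance from the base, and label those of their children which belong to $S$. When a white triangle is reached, its apex and the further vertices of its children are unlabelled, and none of them is a root with a prescribed label.

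Suppose that both children are in $S$ and that both ends of the entry side are labelled. These two labels are distinct, so by \eqref{eq:H} the apex has at most $K$ possible labels. The other two labels are then determined, as $F_0$ is a packing. This step contributes a factor of at most $K(2/n)^3\le y^2$.

In every other case, the children in $S$ can be treated one at a time so that each has at most one labelled vertex when its turn comes. A triangle with one labelled vertex contributes at most $\Delta(H)(2/n)^2\le y$. A triangle with none contributes at most $6f(2/n)^3\le y$. Thus, after the first step, each black triangle costs a factor of at most $y$.

We bound the first step together with the sum over all bases. There are four kinds of first step.
\begin{itemize}
\item Base triangles with no root contribute $O(n\Delta h)\cdot6f(2/n)^3\le fy$.
\item Base triangles with a root contribute $\sum_aO(\Delta h)\deg_H(a)(2/n)^2\le fy$.
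\item Real sides whose white triangle has exactly one child in $S$ contribute at most $fy$, by the same calculation.
\item Real sides whose white triangle has both children in $S$ contribute at most
\[C_0\sum_{ab\in R}|N_H(a)\cap N_H(b)|\,(2/n)^3\le C_0\cdot6fK(2/n)^3\le fy^2.\]
Here we chose an edge $ax$ of $H$ first, and then $b\in N_H(x)\cap N_R(a)$, using \eqref{eq:H}.
\end{itemize}
By \ref{D3}, there is no other possibility. Finally, by \ref{D2} a black triangle shares free positions with at most six others in its frame. It therefore lies in at most $(6e)^s\le17^s$ pieces of size $s$, and the claim follows.
\end{proof}

Put $z:=1700y$. As $h\ge\log n$, Claim~\ref{cl:pieces} gives
\[\sum_Sw(S)z^{-|S|}\le4f\sum_{s\ge1}100^{-s}+4fn^2\sum_{s\ge h}100^{-s}\le f.\]
Suppose that $F_0\subseteq F(\cS)$. The $f$ black triangles of $\cS$ which map to $F_0$ split into pieces with pairwise disjoint sets of free positions. On each of these pieces, a pattern counted by $w$ occurs. Summing over all such collections of pieces and patterns, the probability that $F_0\subseteq F(\cS)$ for some $\cS$ is at most
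\[z^f\prod_S\big(1+w(S)z^{-|S|}\big)\le(ez)^f.\]
Conditioning on $\cE$ at most doubles this, and $2(ez)^f\le(\Delta\La^3/n^2)^f$. This proves \eqref{eq:LDL}, and with it Lemma~\ref{lem:LDL}.\qed

\section{Reduction}\label{sec:reduction}

We now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:tech}. Let $C$ be a sufficiently large constant, and let $G$ be drawn from either of the two models in Theorem~\ref{thm:main}. Set
\[\eps:=\La^{-150},\qquad\xi:=\La^{-290},\qquad d:=\xi np.\]
Independently put each edge of $G$ into $X$ with probability $\xi$, into $G_{\mathrm s}$ with probability $\eps^2$, and into $G'$ otherwise. Further, set
\[p':=(1-\xi-\eps^2)p,\qquad D:=np'^2,\qquad\theta:=\frac\eps D,\qquad q:=\theta\Big(\frac{p'}{1-p}\Big)^3=(1+o(1))\frac{\eps p}n.\]
\emph{Mark} each triangle of $G'$ independently with probability $\theta$. Let $M$ be the set of marked triangles, and let $W$ consist of those which share no edge with another marked triangle.

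Put $\Gamma:=G\setminus\partial W$. In the first stage we reveal
\[\iota:=(\Gamma,\,X,\,G_{\mathrm s},\,M\setminus W),\]
and in the second stage we reveal $W$. We also take an independent $q$-random set $Q$ of triples, which is used only in the analysis.

Whp we have
\begin{equation}\label{eq:typ}
\begin{gathered}
\Delta(G)\le2np,\qquad\Delta(X)\le2d,\qquad\delta_2(X)\ge d^2/(2n),\qquad\Delta(G_{\mathrm s})\le2\eps^2np,\\
\text{all codegrees of $G'$ are }(1\pm\eps^2)D,\qquad\Delta_2(G\cup\partial Q)\le10np^2.
\end{gathered}
\end{equation}
Indeed, in $G(n,p)$ each of these bounds fails at a given vertex or pair with probability at most $n^{-3}$, by Lemma~\ref{lem:readk}. For the last bound, note that a vertex is a common neighbour of a given pair with probability at most $q+(p+nq)^2\le2p^2$, and that the corresponding indicators are read-$2$. Lemma~\ref{lem:parity} transfers the bounds to the conditioned model.

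\subsection{The first stage}

\begin{lemma}\label{lem:nibble}
Whp $G'\setminus\partial W$ has a triangle packing whose leave has maximum degree $O(\eps^2np)$.
\end{lemma}

\begin{proof}
Fix $G'$ satisfying \eqref{eq:typ} and put $G_1:=G'\setminus\partial M$. Let $x$ be a common neighbour of $a$ and $b$ in $G'$. The edges $ax$ and $bx$ lie in $(2\pm3\eps^2)D$ triangles altogether, so both belong to $G_1$ with probability $1-2\eps+O(\eps^2)$. As $x$ varies, these events form a read-$2$ family. By Lemma~\ref{lem:readk}, whp all codegrees of $G_1$ are $(1-2\eps+O(\eps^2))D$.

Consider the hypergraph whose vertices are the edges of $G_1$ and whose edges are the triangles of $G_1$. Its maximum degree is at most $D_1:=\Delta_2(G_1)$. The triangles at a vertex $v$ form a set of size at least $(1-O(\eps^2))D_1\deg_{G_1}(v)/2\ge D_1^{3/2}$. Since $C$ is large, Theorem~\ref{thm:EGJ} applies to these $n$ sets, and $D_1^{-c}\le\eps^2$. We obtain a triangle packing of $G_1$ which covers all but $O(\eps^2np)$ edges at each vertex.

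The remaining edges of $G'\setminus\partial W$ form $\partial(M\setminus W)$. An edge $vx$ of $G'$ lies in this graph with probability at most $2D\theta\cdot6D\theta=12\eps^2$. For fixed $v$, a triangle not containing $v$ influences at most three of these events, and a triangle containing $v$ influences at most $5D$. By Lemma~\ref{lem:readk}, the degree of $v$ in $\partial(M\setminus W)$ exceeds $48\eps^2np$ with probability at most $2\exp(-\Omega(\eps^2/p))\le n^{-2}$.
\end{proof}

\begin{lemma}\label{lem:J}
If $G=G(n,p)$, then whp there is $J\subseteq G_{\mathrm s}$ with $|J|\le\odd(G)/2+\sqrt n$ such that $\Gamma\setminus J$ is divisible.
\end{lemma}

\begin{proof}
The graph $G_{\mathrm s}$ is distributed as $G(n,\eps^2p)$, and $\eps^2p\ge\La^2n^{-1/2}$. So whp it has no independent set of size $\sqrt n$, any two vertices have a common neighbour, and it has at least $2n^{3/2}$ edges.

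The graphs $G$ and $\Gamma$ have the same set $T$ of vertices of odd degree. Take a maximal matching in $G_{\mathrm s}[T]$. Pair up the fewer than $\sqrt n$ unmatched vertices of $T$, and join each pair by a path of length two in $G_{\mathrm s}$. The symmetric difference $J_0$ of the matching and these paths has at most $(|T|+\sqrt n)/2$ edges, and all degrees in $\Gamma\setminus J_0$ are even. Every graph with $n^{3/2}$ edges contains a $4$-cycle, so $G_{\mathrm s}\setminus J_0$ contains two edge-disjoint $4$-cycles. Adding at most two of them to $J_0$ corrects the number of edges modulo $3$.
\end{proof}

\subsection{The second stage}

\begin{lemma}[two-stage revealing]\label{lem:reveal}
For each value of $\iota$, let $\mathcal F(\iota)$ be a family of packings avoiding $\Gamma$. Let $Q'$ be a $(2^{-19}q)$-random set of triples independent of $\iota$. Then
\[\PP[W\text{ contains a member of }\mathcal F(\iota)]\ge\PP[Q'\text{ contains a member of }\mathcal F(\iota)]-o(1).\]
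\end{lemma}

\begin{proof}
Fix a possible value $\iota_0$ of $\iota$. Every packing $P$ avoiding $\Gamma$ is then a possible value of $W$. It corresponds to exactly one outcome: add $\partial P$ to $G'$ and mark the triangles of $P$. This does not affect whether $G$ is divisible. Let $t(P)$ be the number of unmarked triangles of $G'$ in this outcome. In both models,
\begin{equation}\label{eq:posterior}
\PP[\iota=\iota_0,\ W=P]=c(\iota_0)\,q^{|P|}(1-\theta)^{t(P)},
\end{equation}
where $c(\iota_0)$ does not depend on $P$. Since $t$ is non-decreasing, \eqref{eq:posterior} shows that $W$ is $q$-spread. Hence $Z:=W\cup Q$ is $2q$-spread.

Call two triples \emph{adjacent} if they share a pair. There are $O(n^{11})$ sets of nine triples which are connected under adjacency, and $n^{11}q^9=O(n^2p^9)=o(1)$. So whp all components of $Z$ have size at most $8$. By \eqref{eq:typ}, whp the graph $\Gamma\cup\partial Z=G\cup\partial Q$ has all codegrees at most $10np^2$. Condition on values of $\iota$ and $Z$ with these two properties.

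For $P\subseteq Z$, the probability that $P\cup Q=Z$ is proportional to $q^{-|P|}$. So by \eqref{eq:posterior}, $W$ is now distributed on the packings $P\subseteq Z$ avoiding $\Gamma$, with weights $(1-\theta)^{t(P)}$. Adding one triple to $P$ increases $t(P)$ by at most $30np^2$. It therefore multiplies the weight by a factor between $\frac12$ and $1$.

Let $Z_1,\dots,Z_m$ be the components of the set of triples in $Z$ which avoid $\Gamma$. Each $Z_i$ contains at most $2^8$ packings, and different components do not conflict. Consequently, whatever $W$ is outside $Z_i$,
\begin{equation}\label{eq:lower}
\text{each packing in $Z_i$ equals $W\cap Z_i$ with conditional probability at least $2^{-16}$.}
\end{equation}

Let $Z'$ be an independent $2^{-19}$-random subset of $Z$. For $0\le i\le m$ define
\[W_i:=\big(W\cap(Z_1\cup\dots\cup Z_i)\big)\cup\big(Z'\cap(Z_{i+1}\cup\dots\cup Z_m)\big),\]
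and say that $W_i$ \emph{succeeds} if it contains a member of $\mathcal F(\iota)$. We claim that $W_i$ is at least as likely to succeed as $W_{i-1}$.

These two sets agree outside $Z_i$, so condition on their common part $W^*$ there. If $W^*$ contains a member of $\mathcal F(\iota)$, both succeed. If $W^*\cup Z_i$ contains none, both fail. Otherwise, $W_{i-1}$ can only succeed if $Z'$ meets $Z_i$, which has probability at most $8\cdot2^{-19}=2^{-16}$. On the other hand, some $F\in\mathcal F(\iota)$ lies in $W^*\cup Z_i$, and $F\cap Z_i$ is a packing. So $W_i$ succeeds with probability at least $2^{-16}$, by \eqref{eq:lower}. This proves the claim.

It follows that $W=W_m$ is at least as likely to succeed as $W_0$. The set $W_0$ contains every triple of $Z'\cap Q$ which avoids $\Gamma$. Without the conditioning, $Z'\cap Q$ is a $(2^{-19}q)$-random set independent of $\iota$, and the lemma follows.
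\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (i) take $J$ from Lemma~\ref{lem:J}, and in case (ii) take $J:=\emptyset$. Let $P$ be the packing from Lemma~\ref{lem:nibble}, and let $L$ be the union of its leave and $G_{\mathrm s}\setminus J$. Whp these objects exist, and they can be chosen as functions of $\iota$. The graph $\Gamma\setminus J$ is the edge-disjoint union of $\partial P$, $X$ and $L$, so $X\cup L$ is divisible. Moreover, $\Delta(L)=O(\eps^2np)$, which is less than $d/\La^4$. Together with \eqref{eq:typ} and the bounds on $p$, this shows that whp $(\Gamma,X,L)$ is $d$-admissible.

Let $\mathcal F(\iota)$ be the family of its absorbers, or the empty family if the above fails. We have
\[2^{-19}q\ge\La^{-156}p/n=d\La^{134}/n^2.\]
By Theorem~\ref{thm:tech} and Lemma~\ref{lem:reveal}, whp $W$ contains an absorber $F$. Then $P$, $W\setminus F$ and a triangle decomposition of $X\cup L\cup\partial F$ together decompose $G\setminus J$. This proves (ii) and the first statement of (i). The second statement of (i) follows from Lemma~\ref{lem:parity}, since every leave has at least $\odd(G)/2$ edges.
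\end{proof}

\section{Concluding Remarks}\label{sec:conclude}

\paragraph{The logarithmic factor.}
We have made no attempt to optimise $C$, but optimising this proof should not be expected to give Yuster's conjecture in full. Our absorbers are no better than $n^{-3/2}$-spread, and Theorem~\ref{thm:FKNP} loses a logarithm. This points to $p=(\log n)/\sqrt n$ as the limit of the method. For triangle factors, the entropy argument of~\cite{ABC} finds the correct power of the logarithm, and it would be interesting to know whether it can do so here.

\begin{prob}
Does Theorem~\ref{thm:main} hold for $p\ge C\sqrt{\log n/n}$ with some constant $C$?
\end{prob}

\paragraph{Regular graphs and larger cliques.}
Lemma~\ref{lem:reveal} uses the freedom to add a triangle to $G$ without leaving the probability space, so it does not apply as it stands to random regular graphs. For larger cliques the difficulty lies in Section~\ref{sec:frames}. There we use the fact that one path can be completed to many different triangulated polygons, and we know of no equally sparse substitute for $K_k$.

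\begin{prob}
Let $k\ge4$ and $\beta>0$. If $p\ge n^{-2/(k+1)+\beta}$, does $G(n,p)$ whp have a $K_k$-packing which covers all but $O(n)$ edges?
\end{prob}

\end{document}
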